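\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Cb}{\overline{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
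\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Heights of exceptional fibers]{Heights of exceptional fibers in degenerating families of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Zilber--Pink conjecture predicts that few fibers of a family of varieties carry new algebraic cycles. The standard approach to it needs a bound for the height of such a fiber which is polynomial in its degree. We prove this bound for families over a curve with a point of infinite local monodromy. The result holds in every weight and applies to all fibers with small Galois image, provided that the local monodromy avoids three explicit classes. It covers the Noether--Lefschetz fibers of degenerating families of surfaces in $\PP^3$ with full monodromy, and a variant covers Lefschetz pencils of hypersurfaces of odd dimension. The proof replaces $G$-functions by Runge's method on congruence covers.
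\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Consider a smooth projective morphism $f\colon X\to C$, where $C$ is a smooth geometrically connected curve over a number field $K\subset\C$. Let $\Cb$ be the smooth completion of $C$. For $x\in C(\Qb)$ put $d(x):=[K(x):K]$, and let $h(x)\geqslant1$ be a logarithmic Weil height attached to an ample divisor on $\Cb$. Some fibers $X_x$ have algebraic cycles which the generic fiber lacks. The Zilber--Pink conjecture, in its form for variations of Hodge structures \cite{BKU}, predicts that there are finitely many such fibers when the cycle imposes at least two conditions. Here is the basic case.

\begin{conj}\label{ZP}
Let $f$ have relative dimension $2k$ and let $V$ be the primitive middle cohomology of a fiber. Assume that the connected monodromy group is $\mathrm{SO}(V)$ and that $\sum_{p>k}h^{p,2k-p}(V)\geqslant2$. Then $V_x$ contains a non-zero algebraic class for only finitely many $x\in C(\Qb)$.
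\end{conj}

The Pila--Zannier method reduces problems of this kind to two estimates:
\begin{enumerate}
\item[(H)] the height $h(x)$ is bounded polynomially in $d(x)$;
\item[(P)] the complexity of the cycle is bounded polynomially in $d(x)$ and $h(x)$.
\end{enumerate}
For endomorphisms and isogenies of abelian varieties, (P) is due to Masser and W\"ustholz. Inside one isogeny class the height is controlled by a lemma of Faltings. These facts underlie Gao's work \cite{Gao} on the Andr\'e--Pink--Zannier conjecture, which Richard \cite{Ri}, following Richard--Yafaev \cite{RY}, has now proved for the universal abelian variety over $\Qb$. Once the isogeny class is allowed to vary, (H) becomes the main difficulty.

Bounds of type (H) go back to Andr\'e \cite[Chapter X]{An}, who obtained them from $G$-functions at a point of completely multiplicative degeneration. His method has been developed by Daw--Orr \cite{DO} for abelian schemes, and by Papas \cite{Pa1} and Urbanik \cite{Ur} in higher weight. Recently it has been applied at interior points in $\mathcal A_2$ \cite{OAI} and in $Y(1)^3$ \cite{Pa2}. The method needs relations between periods at the archimedean places, and this restricts both the degenerations and the cycles which it can treat. In another direction, Cadoret--Tamagawa \cite{CT} proved in great generality that there are finitely many points of bounded degree with small Galois image. Their proof uses theorems of Faltings and does not bound the heights.

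In this article we prove (H) for degenerating families of any weight. We do not prove Conjecture~\ref{ZP}, because we have no proof of (P) in this generality. Theorem~\ref{Finiteness} shows that for our families nothing else is missing.

\subsection{The height bound}
Let $\V$ be the local system $R^if_*\Z$ modulo torsion, or its primitive part. More generally $\V$ can be any arithmetic local system in the sense of \S\ref{SectionSystems}. After a finite \'etale cover we may assume that its algebraic monodromy group is connected. Let $P\in(\Cb\setminus C)(K)$ be a point where the local monodromy has infinite order, and let $N\neq0$ be the logarithm of its unipotent part. Let $\g$ be the ideal generated by $N$ in the Lie algebra of the monodromy group. It is semisimple, and we put $D:=\dim\g$.

For $x\in C(\Qb)$, the group $\Gal(\Qb/K(x))$ acts on the fiber $\g_x\otimes\Q_\ell$. We say that $x$ is \textbf{exceptional} if for every prime $\ell$ the image is not open in $\Aut(\g_x\otimes\Q_\ell)$. When $\g$ acts absolutely irreducibly on $\V$, this holds as soon as some algebraic tensor on $\V_x$ is not killed by $\g$ (Lemma~\ref{CyclesExceptional}).

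\begin{defn}\label{Critical}
A nilpotent element $N$ of a complex simple Lie algebra is \textbf{critical} in the following cases, where $N$ is viewed in the standard representation:
\begin{enumerate}
\item the algebra is $\fsp_{2m}$ with $m\geqslant1$, and $N$ has rank $1$;
\item the algebra is $\fso_n$ with $n\geqslant8$, $N^2=0$ and $\rank N\geqslant(n-1)/2$;
\item the algebra is $\fso_7$ or $\fso_8$, and $N$ has Jordan type $(3,1,\dots,1)$.
\end{enumerate}
\end{defn}

\begin{thm}\label{Main}
Assume that no component of $N$ in a simple factor of $\g_\C$ is critical. Then there is a constant $c$ such that every exceptional point $x\in C(\Qb)$ satisfies
\[
h(x)\leqslant c\,d(x)^{10D^2}.
\]
\end{thm}

The theorem has no hypothesis on the codimension, so it applies to likely intersections too. Case (1) of Definition~\ref{Critical} contains the Legendre family, where the conclusion would include a power lower bound for class numbers. In that case we prove the bound for reducible fibers.

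\begin{thm}\label{MainSymplectic}
Assume that $\g=\fsp(V)$, where $V$ is a fiber of $\V_\Q$. There is a constant $c$ with the following property. Let $L/K$ be finite and $x\in C(L)$. If $\V_x\otimes\Q_\ell$ is a reducible representation of $\Gal(\Qb/L)$ for every $\ell$, then $h(x)\leqslant c\,[L:K]^{10D^2}$.
\end{thm}

\subsection{Algebraic cycles}

\begin{cor}\label{Hypersurfaces}
In each of the following cases, $h(x)\leqslant c\,d(x)^\kappa$ with $c$ and $\kappa$ independent of $x$.
\begin{enumerate}
\item $f$ is a family of surfaces of degree at least $4$ in $\PP^3$, with connected monodromy group $\mathrm{SO}(V)$ and with a point of infinite local monodromy, and $X_x$ has geometric Picard number greater than $1$.
\item $f$ is the smooth part of a Lefschetz pencil of hypersurfaces in $\PP^{2k}$ whose middle cohomology has Hodge level greater than $1$, and the Abel--Jacobi map of $X_x$ is non-zero on algebraically trivial cycles of codimension $k$.
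\end{enumerate}
\end{cor}

\begin{thm}\label{Finiteness}
In the situation of Conjecture~\ref{ZP}, assume that $\dim V\geqslant7$ and that $N$ is non-zero and not critical at some point of $\Cb\setminus C$. Then for every $A>0$ there are only finitely many $x\in C(\Qb)$ such that $V_x$ contains a non-zero integral algebraic class $v$ with $|v\cdot v|\leqslant A\,(d(x)h(x))^A$.
\end{thm}

Let us describe the proof of Theorem~\ref{Main}. The height of $x$ is a sum over the places at which $x$ is close to $P$. Each such place selects a conjugate of the line $\F_\ell N$ in $\g_x/\ell$. We show that if $h(x)$ is large, then these lines are equidistributed, and independently so for any two primes $\ell$ up to a small power of $h(x)$. At almost all finite places the line lies in the reduction of the Lie algebra of the Galois image, so these places carry little of the height. There remain $O(d(x))$ places of $K(x)$, and these are too few to give independence for many primes.

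The equidistribution statement is a form of Weil's decomposition theorem as refined by Sprind\v{z}uk and Bombieri \cite{Bom}. We need it with a polynomial dependence on the cover, and we obtain this from the Hodge index theorem with Green functions supported on discs, in the spirit of Bost \cite{Bost}. Comparing the number of places with the number of Galois orbits of cusps is Runge's method. It was applied to modular curves by Bilu--Parent \cite{BP} and to Siegel varieties by Le~Fourn \cite{LF}.

\subsection*{Structure of the paper}
In \S\ref{SectionSystems} we fix the setting and define the congruence covers. In \S\ref{SectionOrbits} we show that a small Galois image cannot act transitively on the conjugates of $\F_\ell N$; Definition~\ref{Critical} is used only there. The equidistribution theorem is proved in \S\ref{SectionEstimate}. Theorems~\ref{Main} and~\ref{MainSymplectic} are deduced in \S\ref{SectionEnd}, and the statements on cycles in \S\ref{SectionCycles}.

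\section{Arithmetic local systems}\label{SectionSystems}

\subsection{Definitions and reductions}
\begin{defn}
An \textbf{arithmetic local system} on $C$ is a local system $\V$ of finite free $\Z$-modules on $C(\C)$, whose algebraic monodromy group has semisimple Lie algebra, together with the following data: a model $\mathcal C$ of $C$ over a ring of $S$-integers of $K$ and, for every prime $\ell$, a lisse $\Z_\ell$-sheaf on $\mathcal C[1/\ell]$ which induces $\V\otimes\Z_\ell$.
\end{defn}

The examples in the introduction are arithmetic by smooth proper base change and \cite[4.2.9]{De1}. The local monodromy of an arithmetic local system is quasi-unipotent by Grothendieck's theorem.

The group $\pi_1(C)$ normalizes the geometric monodromy group. It is generated by $\pi_1(C_{\Qb})$ and a decomposition group at $P$, and the latter preserves $\Q_\ell N$. Hence $\pi_1(C)$ acts on $\g\otimes\Q_\ell$. We use the lattice $\g\cap\operatorname{End}(\V)$ to define $\g\otimes\Z_\ell$ and $\g/m$.

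For $x\in C(L)$ write $G_L:=\Gal(\Qb/L)$. Since all derivations of $\g$ are inner, the image of $G_L$ in $\Aut(\g_x\otimes\Q_\ell)$ has a Lie algebra $\h_\ell\subset\g_x\otimes\Q_\ell$. Let $\bar\h_\ell\subset\g_x/\ell$ be the reduction of $\h_\ell\cap(\g_x\otimes\Z_\ell)$. It is a $G_L$-stable subalgebra of the same dimension as $\h_\ell$. The point $x$ is exceptional iff $\h_\ell$ is a proper subalgebra for every $\ell$.

We are free to enlarge $K$ and to replace $C$ by a finite \'etale cover. Indeed, degrees and heights change by bounded factors, $N$ is multiplied by a positive integer, and $\h_\ell$ does not change. So we assume that the local monodromy at $P$ is $\exp N$.

Let $G$ be the simply connected $\Q$-group with Lie algebra $\g$. The cokernel of $G(\Q)\to G^{\mathrm{ad}}(\Q)$ is abelian of finite exponent. So we may also assume that the monodromy group of $\g$ is the image of a finitely generated Zariski dense subgroup $\Gamma$ of $G(\Q)$. By the strong approximation theorem \cite[\S5]{No}, such a group surjects onto $G(\Z/m)$ for all $m$ prime to some fixed integer.

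Complete $N$ to an $\fsl_2$-triple over $\Q$. Let $\lambda$ be the associated cocharacter of $G$, so that $\Ad(\lambda(s))N=s^2N$. Let $Z$ be the identity component of the centralizer of $N$ in $G$. Fix a number field $F$ over which $G$ is split and all characters of $Z\cdot\lambda(\mathbb G_m)$ are defined.

We call a prime $\ell$ \textbf{admissible} if it splits completely in $F$ and exceeds a constant $\ell_0$, which does not depend on $x$. We take $\ell_0$ so large that strong approximation applies, $G$ has split semisimple reduction, $\ad$ is injective modulo $\ell$, $\exp$ and $\log$ are defined modulo $\ell$, and the $\Gamma$-conjugates of $N$ span $\g/\ell$. It will be enlarged once more in \S\ref{SectionEnd}. For admissible $\ell$ we have $(\ell-1)^D\leqslant|G(\F_\ell)|\leqslant\ell^D$. Define
\[
\Omega_\ell:=\{\F_\ell\cdot\Ad(g)N\mid g\in G(\F_\ell)\}\subset\PP(\g/\ell).
\]

\begin{lemma}\label{Hyperplane}
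There is a constant $c_1$ such that, for every admissible $\ell$, a proper subspace of $\g/\ell$ contains at most $c_1|\Omega_\ell|/\ell$ elements of $\Omega_\ell$.
\end{lemma}
\begin{proof}
If $\xi$ is a non-zero linear form, then $g\mapsto\xi(\Ad(g)N)$ is a non-zero function of bounded degree on the geometrically irreducible variety $G_{\F_\ell}$. It has $O(\ell^{D-1})$ zeros in $G(\F_\ell)$.
\end{proof}

\subsection{Congruence covers}\label{Covers}
Fix $x\in C(L)$ and take it as base point. Let $m$ be a product of distinct admissible primes. Consider the finite \'etale $C_{\Qb}$-scheme of isomorphisms from the constant sheaf $\g_x/m$ to the local system $\g/m$. Let $x_m$ be its point above $x$ given by the identity, and let $C_m$ be the smooth completion of the component containing $x_m$. Then $C_m\to\Cb$ is a Galois cover. Its group $\Delta_m$ is the image of $G(\Z/m)$ in $\Aut(\g_x/m)$, so $|\Delta_m|\leqslant m^D$.

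The stabilizer of a point of $C_m$ above $P$ is generated by a conjugate of $\exp(\ad N)$. Taking logarithms, we get a $\Delta_m$-equivariant map
\begin{equation}\label{CuspsToLines}
\{\text{points of $C_m$ above $P$}\}\longrightarrow\prod_{\ell\mid m}\Omega_\ell .
\end{equation}
The group $\Delta_m$ is transitive on both sides, so all fibers of \eqref{CuspsToLines} have the same size. These maps are compatible with the projections $C_m\to C_\ell$.

For $\sigma\in G_L$ there is a unique $\sigma$-semilinear automorphism of $C_m$ over $\Cb$ which fixes $x_m$. It acts on $\Delta_m$ as conjugation by the image of $\sigma$ in $\Aut(\g_x/m)$. Hence $G_L$ preserves $\Omega_\ell$, and \eqref{CuspsToLines} is $G_L$-equivariant.

\section{Orbits of nilpotent lines}\label{SectionOrbits}
This section is devoted to the following statement.

\begin{prop}\label{Intransitive}
Assume that no component of $N$ is critical. Then for all sufficiently large admissible $\ell$, no closed non-open subgroup of $\Aut(\g\otimes\Z_\ell)$ acts transitively on $\Omega_\ell$.
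\end{prop}

Let $k$ be a non-principal ultraproduct of fields $\F_\ell$ with $\ell$ admissible. It has characteristic $0$, it contains $F$, and $[k^\times:k^{\times2}]=2$. By the Lang--Weil estimate, every geometrically irreducible $k$-variety has a $k$-point. Put
\[
\Omega:=\{k\cdot\Ad(g)N\mid g\in G(k)\}.
\]
Let $\cO\subset\g_{\bar k}$ be the adjoint orbit of $N$ and let $\langle\ ,\ \rangle$ be the Killing form. If $\h$ is the Lie algebra of a reductive $k$-subgroup of $\Aut(\g)$, then this form is non-degenerate on $\h$. We write $\pi\colon\g_k\to\h$ for the orthogonal projection, and we put $q(X):=\langle\pi X,X\rangle$.

\subsection{The case where $q$ vanishes on the orbit}
\begin{lemma}\label{Vanishing}
Assume that $\g_k$ is simple, that $N$ is not critical, that $0\neq\h\neq\g_k$ and that $q$ vanishes on $\cO$. Then some line of $\Omega$ lies in $\h$.
\end{lemma}
\begin{proof}
We work over $\bar k$ except when rational points are mentioned, and we refer to \cite{CM} for nilpotent orbits. The closure of $\cO$ contains the minimal orbit $\cO_{\min}$, which consists of the long root vectors. Let $\fs$ be the Lie algebra of a maximal torus of the group defining $\h$.

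\emph{Step 1. Let $\ft\supset\fs$ be a Cartan subalgebra of $\g$ and let $\alpha$ be a long root with $\alpha|_\fs\neq0$. Then $\pi X_\alpha\neq0$, and so $\alpha|_\fs$ is a root of $\h$.}

The form $q$ vanishes on the nilpotent cone of the $\fsl_2$ spanned by $X_\alpha,H_\alpha,X_{-\alpha}$. So on this subalgebra it is a multiple of $\langle\ ,\ \rangle$. Since $\pi$ commutes with $\ad\fs$, it induces the orthogonal projection $\ft\to\fs$. The Killing form is positive definite on rational cocharacters, and hence $q(H_\alpha)\neq0$. Therefore $\langle\pi X_\alpha,X_{-\alpha}\rangle\neq0$.

\emph{Step 2. If $\g$ is not symplectic, then $\h$ is simple.}

The long roots span $\ft^*$, so $\h$ has no center by Step 1. Suppose that $s_1,s_2\in\fs$ are non-zero and lie in different simple ideals of $\h$. By Step 1 the non-zero quadratic form $\alpha\mapsto\alpha(s_1)\alpha(s_2)$ vanishes on all long roots. These form an irreducible simply laced root system. In such a system the sum of the simple roots along a path of the Dynkin diagram is a root. By induction on the length of the path, the associated bilinear form vanishes on every pair of simple roots. This is a contradiction.

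\emph{Step 3. The case $\cO=\cO_{\min}$.}

Here $\g$ is not symplectic, so $\h$ is simple. Choose a cocharacter in $\fs$ which separates the weights of $\fs$ on $\g$, and let $E\subset\g$ be its top eigenspace. Then $E$ is irreducible under the Levi subgroup centralizing $\fs$. The closed orbit of this group in $\PP(E)$ consists of long root lines for Cartan subalgebras containing $\fs$. Now $\pi$ maps $E$ into $E\cap\h$, which has dimension at most $1$, and by Step 1 it vanishes at no point of the closed orbit. So this projective variety misses a hyperplane, and is a point. Thus $E$ is a line, and it is the highest root line of $\h$.

It follows that the minimal orbit of $\h$ lies in $\cO_{\min}$. It is a geometrically irreducible $k$-variety, so it has a $k$-point. This point spans a line of $\Omega$, because $G(k)$ is transitive on the $k$-points of the flag variety $\PP(\cO_{\min})$.

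\emph{Step 4. The case $\cO\neq\cO_{\min}$.}

The space of quadratic forms on $\g$ is the sum of the Cartan square of $\g$, the line of the Killing form, and a submodule $R$. By a theorem of Kostant (see \cite{Li}), the Killing form and $R$ cut out the closure of $\cO_{\min}$. So $R$ does not vanish on $\cO$, and the Cartan square does not vanish on $\cO$ either. The forms which vanish on $\cO$ make up a submodule, and this submodule contains $q$. Moreover $q$ is not a multiple of the Killing form, since $\pi\neq0,1$.

For the exceptional types $R$ is irreducible, so these types cannot occur. Let $\g$ be classical, with standard representation $W$ of dimension $n$. We rescale the Killing form to be the trace form of $W$, and we assume $n\geqslant7$ in the orthogonal case. Then $R=R_1\oplus R_2$, where $R_1$ is irreducible and is spanned by the entries of the traceless part of $X^2$. For $\fsl(W)$ and $\fsp(W)$, the module $R_2$ is zero or irreducible. For $\fso(W)=\bigwedge^2W$, it is spanned by the coordinates of $X\wedge X$ and is irreducible if $n\neq8$.

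Suppose $\g=\fsl(W)$ or $\fsp(W)$. If $R_2\neq0$, then the closure of $\cO$ contains the elements of rank $2$ and square zero. On these $R_1$ vanishes, so $R_2$ does not. In all cases, therefore, $q(X)=\tr(AX^2)$ for some $A\in\operatorname{End}(W)$.
\begin{itemize}
\item For $\fsl(W)$, the matrix $A$ is determined by $q$, so it commutes with $\h$. Suppose that $W=W_1\oplus W_2$ is a non-trivial $\h$-stable decomposition, and choose $\ft$ preserving it. The root vectors in $\operatorname{Hom}(W_1,W_2)$ are orthogonal to $\h$. Their roots span $\ft^*$ and vanish on $\fs$ by Step 1, which is absurd. So $W$ is irreducible and $A$ is scalar, a contradiction.
\item For $\fsp(W)=\operatorname{Sym}^2W$, take $A$ self-adjoint, with eigenvalues $a_i$. Then $\pi X=(AX+XA)/2$, and the eigenvalues of $\pi$ are $(a_i+a_j)/2$ for $i\leqslant j$. These lie in $\{0,1\}$, so all $a_i$ are equal and $\pi$ is $0$ or $1$, a contradiction.
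\end{itemize}

Hence $\g=\fso(W)$. If $N^2\neq0$ and $\rank N\geqslant4$, then no summand of $R$ vanishes on $\cO$, a contradiction. (For $n=8$, note that the closure of $\cO$ contains the orbit of type $(3,2,2,1)$. This orbit is stable under $\mathrm O(W)$, which exchanges the two halves of $R_2$.) Two cases remain.

Suppose that $N$ has type $(3,1,\dots,1)$, so that $n\geqslant9$. Then $q(X)$ is the sum of $\tau\langle X,X\rangle$, for a scalar $\tau$, and a linear form in $X\wedge X$. The trace of $\pi$ gives $\dim\h=\tau n(n-1)/2$, so $0<\tau<1$. The space $\ft$ has an orthogonal basis of elements of rank $2$, so the trace of $\pi|_\ft$ gives $r:=\rank\h=\tau\lfloor n/2\rfloor$. Therefore
\[
2r+2\leqslant n\leqslant 1+(\dim\h)/r .
\]
By Step 2, $\h$ is simple. For $G_2,F_4,E_6,E_7,E_8$ the right side is $8,14,14,20,32$. This contradicts either $n\geqslant9$ or the faithfulness of $W$. For classical $\h$ the inequalities force $n=2r+2$ and type $B_r$ or $C_r$, with $r\geqslant4$. Then $W$ has a trivial summand, so $\h$ kills an anisotropic vector $v$. Thus $q(v\wedge u)=0$ for all $u$, which gives $\tau=0$. This is again a contradiction.

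So $N^2=0$ and $4\leqslant\rank N\leqslant(n-2)/2$. Then $q(X)=\tr(AX^2)$ with $A$ self-adjoint and defined over $k$, and the eigenvalues of $\pi$ are $(a_i+a_j)/2$ for $i<j$. They take exactly two values. So $A$ has exactly two eigenvalues, one of which is simple, with an anisotropic eigenvector $v$ defined over $k$. The eigenspaces of $\pi$ are $\bigwedge^2v^\perp$ and $v\wedge v^\perp$. Only the first is a subalgebra, so $\h$ is the annihilator of $v$.

The non-degenerate space $\ker N/\operatorname{im}N$ has dimension at least $2$, so it represents every element of $k^\times$. Hence $\ker N$ contains a $k$-rational vector $v'$ of the same length as $v$. The elements of $G$ which carry $v'$ to $v$ form a torsor under the connected group $\mathrm{Spin}(v^\perp)$, so there is one, $g$, in $G(k)$. Then $\Ad(g)N\in\h$.
\end{proof}

\subsection{The general case}
We use the following theorem of Brylinski--Kostant \cite[\S4]{BK}. Let $\g$ be simple, and grade the ring of regular functions on $G/Z$, the universal cover of $\cO$, by right translation by $\lambda$. Thus linear forms on $\g$ have degree $2$. If there is a non-zero function of degree $1$, then $N$ is as in Definition~\ref{Critical}(1).

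\begin{lemma}\label{AlgebraicSubgroup}
Assume that no component of $N$ is critical. Let $H\subset\Aut(\g)$ be an algebraic $k$-subgroup with $\h:=\Lie H\neq\g_k$. Then $\Omega$ is not contained in one orbit of $H(k)$.
\end{lemma}
\begin{proof}
The lines of $\Omega$ span $\g_k$. Suppose first that the unipotent radical of $H$ has a Lie algebra $\mathfrak u\neq0$. Since $G$ is split, $\mathfrak u$ lies in the nilradical of a Borel subalgebra over $k$, and this nilradical also contains a line of $\Omega$. So some, but not all, lines of $\Omega$ are orthogonal to $\mathfrak u$, and we are done. From now on $H$ is reductive.

\emph{Case i: $q$ does not vanish on $\cO$.} For $X\in\g_k$, the class of $q(X)$ in $\{0\}\cup k^\times/k^{\times2}$ is an $H(k)$-invariant of the line $kX$. We show that it is not constant on $\Omega$. Put $Q(g):=q(\Ad(g)N)$. The ring $\bar k[G]$ is factorial and its units are constant. If $Q$ is not a square in this ring, then for every $a\in k^\times$ the variety $y^2=aQ(g)\neq0$ is geometrically irreducible. So both non-zero classes occur.

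Otherwise $Q=a\varphi^2$ with $a\in k^\times$ and $\varphi\in k[G]$. Write $\varphi=\prod\varphi_j$ with $\varphi_j$ irreducible over $\bar k$. Under right translation by the connected group $Z\cdot\lambda(\mathbb G_m)$, each $\varphi_j$ transforms by a character $\chi_j$. Write $\chi_j(\lambda(s))=s^{m_j}$; then $\sum m_j=2$. As $\varphi_j$ is fixed by $\exp N$, it is a highest weight vector for our $\fsl_2$, and $m_j\geqslant0$. If $m_j=0$, then the line of $\varphi_j$ is stable under $\fsl_2$ and $\Lie Z$. These generate $\g$, so $\varphi_j$ would be constant. Hence all $m_j\geqslant1$.

If the zero set of some $\varphi_j$ is defined over $k$, then it has a $k$-point. In that case $q$ vanishes on some, but not all, lines of $\Omega$. If not, there are exactly two factors, and they are conjugate over $k$ up to scalars. By the choice of $F$ we have $\chi_1=\chi_2$, so $\chi_1$ is trivial on $Z$ and $m_1=1$. Thus $\varphi_1$ is a function of degree $1$ on $G/Z$. This variety is a product over the simple factors of $\g$, and all gradings are non-negative. So one factor has a function of degree $1$, which contradicts the theorem of Brylinski--Kostant.

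\emph{Case ii: $q$ vanishes on $\cO$.} Write $\g_k=\bigoplus\g_i$ as a sum of simple ideals. Then $\cO=\prod\cO_i$, where $\cO_i$ is a cone spanning $\g_i$. So $q$ vanishes on each $\cO_i$, and $\langle\pi\g_i,\g_j\rangle=0$ for $i\neq j$. Hence $\h=\bigoplus\h_i$ with $\h_i\subset\g_i$.

If $0\neq\h_i\neq\g_i$ for some $i$, consider the number of indices $j$ with $X_j\in\h$. It is an $H(k)$-invariant of the line $kX$, and it is not constant on $\Omega$ by Lemma~\ref{Vanishing} applied to $\g_i$. Otherwise $\h$ is an ideal. Then $H$ acts on the complementary ideal through a finite group, while $\Omega$ projects onto infinitely many lines of that ideal.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Intransitive}]
Suppose that there are counterexamples $\Phi_\ell$ for infinitely many $\ell$, with Lie algebras $\h_\ell$. Form the ultraproduct over these primes. The reductions of the $\Phi_\ell$ give a subgroup $\Phi\subset\Aut(\g)(k)$ which is transitive on $\Omega$. By Lemma~\ref{AlgebraicSubgroup}, the Zariski closure of $\Phi$ has Lie algebra $\g_k$.

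The group $\Phi$ normalizes the ultraproduct of the $\bar\h_\ell$, which is therefore a proper ideal $\g'$. Let $\g''\neq0$ be its complement. For almost all $\ell$ in the sense of the ultrafilter, $\h_\ell\cap(\g\otimes\Z_\ell)$ is then the graph of a Lie homomorphism $\g'_{\Z_\ell}\to\ell\g''_{\Z_\ell}$. This homomorphism is zero because $\g'_{\Z_\ell}$ is perfect. So $\Phi_\ell$ acts on $\g''_{\Q_\ell}$ through a finite group. By Jordan's theorem this finite group has an abelian subgroup of index bounded in terms of $D$. Hence $\Phi$ acts on $\g''$ through a virtually abelian group, which contradicts the previous paragraph.
\end{proof}

\section{Diophantine estimate}\label{SectionEstimate}

\subsection{Discs}
For a place $w$ of $\Qb$, let $|\cdot|_w$ extend the usual absolute value on $\Q$. Let $\mu$ be the measure on the set of places which gives mass $[L_v:\Q_v]/[L:\Q]$ to the places above a place $v$ of a number field $L$. The product formula reads $\int\log|a|_w\,d\mu=0$. At finite places we use Berkovich spaces.

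Fix $t\in K(C)$ with only simple zeros, such that $P$ is its only zero in $\Cb\setminus C$. Let $B\subset\Qb$ consist of the finite critical values of $t$ and its finite values on $\Cb\setminus C$. In particular $0\in B$. In this section implied constants depend only on $C$, $t$ and $h$.

Let $n\geqslant2\deg t$ be an integer. Put $\theta_w:=2$ if $w$ is archimedean, and $\theta_w:=1$ if $w$ lies above a prime $p>n$. For each $p\leqslant n$ choose an element of $p^\Q\cap[2n,3n]$ and call it $\theta_w$ for all $w\mid p$. Then $\int\log\theta_w\,d\mu\ll n$ by Chebyshev's estimate.

\begin{lemma}\label{Splitting}
Let $Y\to\PP^1$ be a finite morphism of smooth projective curves over $\Qb$, of degree at most $n$. If it is unramified over an open $w$-adic disc of radius $r$, then it is a trivial cover over every open subdisc of radius $r/\theta_w$.
\end{lemma}
\begin{proof}
The archimedean case is clear. For $w\mid p$ we use the theorem of Dwork--Robba \cite{DR} (see also \cite{BB}). It states that if an algebraic function of degree at most $n$ has all its branches analytic at every point of an open disc of radius $r$, then they have radius of convergence at least $r/(np^{1/(p-1)})$, and at least $r$ if $p>n$. Apply it to a primitive element which is integral over the affine line. The branches give sections of the cover, and these are disjoint because the cover is \'etale.
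\end{proof}

Define
\[
r_w:=\min\big(1,\ \min_{0\neq b\in B}|b|_w\big),\qquad R_w:=r_w\theta_w^{-n}.
\]
Let $U_w$ be the component of $\{|t|_w<R_w\}\subset\Cb$ which contains $P$. It is a disc with coordinate $t$. For $x\in C(\Qb)$ put
\[
\Lambda_w(x):=\begin{cases}\log(R_w/|t(x)|_w)&\text{if }x\in U_w,\\ 0&\text{otherwise,}\end{cases}
\qquad H(x):=\int\Lambda_w(x)\,d\mu .
\]
For $n=2\deg t$, the function $H$ is a fixed Weil height for the divisor $P$. Passing to a general $n$ changes $\Lambda_w$ by at most the change in $\log R_w$. Hence
\begin{equation}\label{TotalMass}
H(x)\ll h(x)+n^2\qquad\text{and}\qquad h(x)\ll H(x)+n^2 .
\end{equation}
When $H(x)>0$, we define a probability measure on the places by $\nu_x:=H(x)^{-1}\Lambda_w(x)\,\mu$.

Let $Y\to\Cb$ be a connected Galois cover over $\Qb$, \'etale over $C$, such that $t$ has degree at most $n$ on $Y$. Let $P_1,\dots,P_k$ be the points above $P$ and let $e$ be their ramification index, so that $ek\leqslant n$. After the base change $t=s^e$ and normalization, $Y$ becomes unramified over $|s|_w<r_w^{1/e}$. By Lemma~\ref{Splitting} it becomes trivial over $|s|_w<R_w^{1/e}$. Therefore the preimage of $U_w$ in $Y$ is a disjoint union of discs $U_{i,w}\ni P_i$, each with coordinate $t^{1/e}$.

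\subsection{Equidistribution among the cusps}
\begin{prop}\label{Equidistribution}
There is a constant $c_2$, independent of $n$ and $Y$, with the following property. Let $0<\varepsilon\leqslant1$, let $x\in C(\Qb)$ satisfy $h(x)\geqslant c_2n^4\varepsilon^{-2}$, and let $y\in Y(\Qb)$ lie above $x$. Then $H(x)>0$, and for every $i$
\[
\Big|\,\nu_x\{w\mid y\in U_{i,w}\}-\frac1k\Big|\leqslant\frac\varepsilon k .
\]
\end{prop}
\begin{proof}
Write $h=h(x)$ and $H=H(x)$. If $c_2$ is large, then $t(x)\notin B\cup\{\infty\}$, and $H\asymp h$ by \eqref{TotalMass}.

We use the normalized intersection pairing of integrable adelic divisors on $Y$. If $\overline E_1,\overline E_2$ have Green functions $g_{1,w},g_{2,w}$, and $\overline E_1$ has curvature measures $\omega_{1,w}$, then
\begin{equation}\label{Pairing}
\overline E_1\cdot\overline E_2=h_{\overline E_1}(E_2)+\int\Big(\int g_{2,w}\,\omega_{1,w}\Big)d\mu .
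\end{equation}
The Hodge index theorem of Faltings and Hriljac, in the adelic form of \cite{YZ}, says that this pairing is negative semidefinite on divisors of degree $0$.

Let $\overline P_i$ be the divisor $P_i$ with the Green function equal to $e^{-1}\log(R_w/|t|_w)$ on $U_{i,w}$ and to $0$ elsewhere. Put
\[
\rho_w:=\theta_w^{-1}\min\big(1,\ \min_{b\in B}|t(x)-b|_w\big).
\]
By Lemma~\ref{Splitting}, the component of $\{|t-t(x)|_w<\rho_w\}\subset Y$ which contains $y$ is a disc with coordinate $t$. Let $\overline y$ be the divisor $y$ with the Green function equal to $\log(\rho_w/|t-t(x)|_w)$ on this disc and to $0$ elsewhere. All these Green functions define continuous metrics, and they come from a smooth model outside finitely many primes. In each case the curvature is the uniform probability measure on the boundary circle or, at a finite place, the Dirac mass at the boundary point. So the divisors are integrable.

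Each Green function vanishes on the boundary of its disc, and the discs $U_{i,w}$ are disjoint. Thus \eqref{Pairing} and the product formula give
\begin{gather*}
\overline P_i\cdot\overline P_j=0\quad(i\neq j),\qquad
a:=-\overline P_i^{\,2}=-\frac1e\int\log R_w\,d\mu\ll n^2,\\
-\overline y^{\,2}=-\int\log\rho_w\,d\mu\ll h+n .
\end{gather*}

Let $H_i$ be the integral of $\Lambda_w(x)$ over the places with $y\in U_{i,w}$, so that $\sum H_i=H$. Put $m_i:=\overline P_i\cdot\overline y$. We claim that
\begin{equation}\label{Mixed}
0\leqslant m_i-H_i/e\leqslant\log2 .
\end{equation}
The first term of \eqref{Pairing} is $H_i/e$. At a finite place the second term is $0$, because $\rho_w\leqslant|t(x)|_w$, so that the disc around $y$ does not contain the boundary point of $U_{i,w}$. At an archimedean place $\rho_w\leqslant|t(x)|_w/2$. So $|t|_w>\rho_w$ on the disc around $y$, and the Green function of $\overline y$ is at most $\log^+|1-t(x)/t|_w^{-1}$. By Jensen's formula, the mean of this function on any circle $|t|_w=R$ is at most $\log2$. This proves \eqref{Mixed}.

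For $i\neq j$ apply the Cauchy--Schwarz inequality to the divisors $\overline P_i-\overline P_j$ and $\overline y-\frac12(\overline P_i+\overline P_j)$, which have degree $0$. We get
\[
(m_i-m_j)^2\leqslant2a\Big(-\overline y^{\,2}+m_i+m_j+\frac a2\Big)\ll n^2h .
\]
With \eqref{Mixed} this gives $|H_i-H_j|\ll en\sqrt h$, and hence $|H_i-H/k|\ll en\sqrt h$. As $ek\leqslant n$ and $H\asymp h$, we obtain $|H_i/H-1/k|\ll n^2/(k\sqrt h)$. This is at most $\varepsilon/k$ if $c_2$ is large enough.
\end{proof}

\subsection{The line attached to a place}
Let $x\in C(L)$, and let $\ell$ be an admissible prime with $\ell^D\deg t\leqslant n$. If $x\in U_w$, then $x_\ell$ lies in the disc around exactly one point of $C_\ell$ above $P$. Let $\xi_\ell(w)\in\Omega_\ell$ be the image of that point under \eqref{CuspsToLines}. By \S\ref{Covers},
\begin{equation}\label{Equivariance}
\xi_\ell(\sigma w)=\sigma\,\xi_\ell(w)\qquad\text{for }\sigma\in G_L .
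\end{equation}

Enlarge the finite set $S$ of places of $K$ so that it contains the archimedean places and the following holds outside $S$: the model $\mathcal C$ is the complement of an \'etale divisor in a smooth projective model of $\Cb$, and $t$ is a local equation for the section $P$.

\begin{lemma}\label{FinitePlaces}
If $w$ lies above neither $S$ nor $\ell$, and $x\in U_w$, then $\xi_\ell(w)\subset\bar\h_\ell$.
\end{lemma}
\begin{proof}
Let $R$ be the ring of integers of the completed maximal unramified extension of $K$ at $w$, and put $T:=\operatorname{Spec}R[[t]][1/t]$. The point $x$ reduces to $P$, so $w$-adically it factors through the natural morphism $T\to\mathcal C[1/\ell]$.

Finite \'etale covers of $T$ are tame along $t=0$, because the generic point of this divisor has characteristic $0$. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, the connected ones are obtained by extracting roots of $t$ of order prime to the residue characteristic. So the geometric inertia group at $P$ surjects onto $\pi_1(T,x)$. The image of this group in $\Aut(\g_x\otimes\Z_\ell)$ is therefore $\exp(\Z_\ell\ad N_w)$ for a conjugate $N_w$ of $N$.

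Pull back the scheme of isomorphisms of \S\ref{Covers} to $T$. Its component through $x_\ell$ is a Kummer cover, so it has a single point above $P$, and this is the point which defines $\xi_\ell(w)$. Its stabilizer is the image of $\pi_1(T,x)$. Hence $N_w$ spans $\xi_\ell(w)$ modulo $\ell$.

Finally $t(x)$ has positive valuation, so the inertia group of $w$ in $G_L$ has open image in $\pi_1(T,x)$. Thus $N_w\in\h_\ell$.
\end{proof}

\section{End of the proof of the height bound}\label{SectionEnd}

\begin{thm}\label{Runge}
There is a constant $c$ with the following property. Let $x\in C(L)$ and $d:=[L:K]$. Assume that for every admissible $\ell$ the algebra $\h_\ell$ is proper and $G_L$ is not transitive on $\Omega_\ell$. Then $h(x)\leqslant c\,d^{10D^2}$.
\end{thm}
\begin{proof}
Put
\[
M:=(|S|+[K:\Q])\,d,\qquad\varepsilon:=\frac1{4(M+1)} .
\]
Admissible primes have positive density. So there is a set $\mathcal L$ of $M+1$ admissible primes, all at most $z$, where $z\ll d^2$. For the same reason there is an admissible prime $q$ with
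\[
2\max(1,c_1)\,z^D\varepsilon^{-1}\leqslant q\ll d^{2D+1}.
\]
Take $n:=2q^D\deg t$. Since $D\geqslant3$, we have $q\geqslant z^2$. So \S\ref{SectionEstimate} applies, with the same measure $\nu_x$, to the covers $C_q$, $C_\ell$ and $C_{\ell\ell'}$ for distinct $\ell,\ell'\in\mathcal L$. Moreover
\[
n^4\varepsilon^{-2}\ll d^{8D^2+4D+2}\leqslant d^{10D^2}.
\]
It is therefore enough to derive a contradiction from the inequality $h(x)\geqslant c_2n^4\varepsilon^{-2}$.

Assume this inequality, and let $m$ be one of $q$, $\ell$, $\ell\ell'$. By Proposition~\ref{Equidistribution} and \eqref{CuspsToLines}, the image of $\nu_x$ under $(\xi_p)_{p\mid m}$ has density between $1-\varepsilon$ and $1+\varepsilon$ with respect to the uniform probability measure on $\prod_{p\mid m}\Omega_p$.

Let $\Sigma$ be the set of places $w$ with $x\in U_w$ which lie above $S$ or above $q$. They lie above at most $M$ places of $L$. At every other place with $x\in U_w$, the line $\xi_q(w)$ lies in the proper subspace $\bar\h_q$, by Lemma~\ref{FinitePlaces}. So Lemma~\ref{Hyperplane} gives
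\begin{equation}\label{FewPlaces}
1-\nu_x(\Sigma)\leqslant\frac{2c_1}q\leqslant\varepsilon z^{-D}.
\end{equation}

For $\ell\in\mathcal L$ the group $G_L$ has at least two orbits on $\Omega_\ell$. So there is a $G_L$-invariant function $\psi_\ell\colon\Omega_\ell\to\R$ with mean $0$ and mean square $1$. It satisfies $|\psi_\ell|\leqslant|\Omega_\ell|^{1/2}\leqslant z^{D/2}$. Put $\Psi_\ell(w):=\psi_\ell(\xi_\ell(w))$.

For the uniform measures, the product $\psi_\ell\psi_{\ell'}$ has mean $\delta_{\ell\ell'}$, and its absolute value has mean at most $1$. Hence $\int\Psi_\ell\Psi_{\ell'}\,d\nu_x$ differs from $\delta_{\ell\ell'}$ by at most $\varepsilon$. By \eqref{FewPlaces},
\[
\Big|\int_\Sigma\Psi_\ell\Psi_{\ell'}\,d\nu_x-\delta_{\ell\ell'}\Big|\leqslant2\varepsilon=\frac1{2(M+1)}\qquad(\ell,\ell'\in\mathcal L).
\]
So this Gram matrix is invertible, and the $M+1$ functions $\Psi_\ell$ are linearly independent on $\Sigma$. But by \eqref{Equivariance}, the value $\Psi_\ell(w)$ depends only on the place of $L$ below $w$. The functions on $\Sigma$ with this property form a space of dimension at most $M$. This is the desired contradiction.
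\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Enlarge $\ell_0$ so that Proposition~\ref{Intransitive} holds for all admissible primes. Then every exceptional point satisfies the hypotheses of Theorem~\ref{Runge} with $L=K(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainSymplectic}]
The Lie algebra of the image of $G_L$ in $\mathrm{GL}(\V_x\otimes\Q_\ell)$ lies in the sum of $\fsp$ and the scalars. So a $G_L$-stable subspace is stable under $\h_\ell$, and $x$ is exceptional. If $\rank N\geqslant2$, apply Theorem~\ref{Main}. If $\rank N=1$, then taking images identifies $\Omega_\ell$ with $\PP(\V_x/\ell)$, compatibly with $G_L$. The representation $\V_x/\ell$ is reducible, so $G_L$ is not transitive on its lines. Now apply Theorem~\ref{Runge}.
\end{proof}

\section{Applications to algebraic cycles}\label{SectionCycles}

\subsection{Heights}
\begin{lemma}\label{CyclesExceptional}
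Assume that $\g$ acts absolutely irreducibly on $V$. Let $v$ be a rational tensor on $V_x$ which is not killed by $\g$. If for every $\ell$ the line $\Q_\ell v$ is stable under an open subgroup of $G_{K(x)}$, for example if $v$ is algebraic, then $x$ is exceptional.
\end{lemma}
\begin{proof}
The Lie algebra of the Galois image normalizes $\g$. By Schur's lemma it lies in the sum of $\g\otimes\Q_\ell$ and the scalars. Hence $\h_\ell$ preserves $\Q_\ell v$. The semisimple algebra $\g$ does not preserve this line, since it would then kill $v$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Hypersurfaces}]
(1) Let $\delta$ be the degree. Here $\g=\fso(V)$ with $\dim V\geqslant21$, and $x$ is exceptional by Lemma~\ref{CyclesExceptional}. It remains to exclude case (2) of Definition~\ref{Critical}. If $N^2=0$, then $\rank N$ is the dimension of the weight $3$ part of the limit mixed Hodge structure. This part has types $(2,1)$ and $(1,2)$, so $\rank N\leqslant2h^{2,0}$. On the other hand
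\[
\dim V-4h^{2,0}=h^{1,1}-1-2h^{2,0}=\frac{\delta^3-4\delta+3}3>1 .
\]
So $N$ is not critical, and Theorem~\ref{Main} applies.

(2) The local monodromy at a nodal fiber is a non-trivial transvection, and the monodromy is Zariski dense in $\mathrm{Sp}(V)$ by \cite[5.10]{De2}. Let $W\subset V_x$ be the sum of the images of $H^1(T,\Q)$ under all algebraic correspondences from curves $T$. By specialization it is enough to use curves and correspondences over $\Qb$, so $W\otimes\Q_\ell$ is stable under $G_{K(x)}$. The hypothesis on the Abel--Jacobi map gives $W\neq0$. Since $W$ has level $1$, we also have $W\neq V_x$. So Theorem~\ref{MainSymplectic} applies.
\end{proof}

\subsection{Application of Pila--Wilkie}
We use the following form of the counting theorem, due to Habegger--Pila \cite[Corollary 7.2]{HP}. Let $\mathcal Z\subset\R^a\times\R^b$ be definable in $\R_{\mathrm{an},\exp}$ and let $\eta>0$. There is a constant $c$ with the following property. Suppose that the points $(v,z)\in\mathcal Z$ with $v$ rational of height at most $T$ have more than $cT^\eta$ distinct second coordinates. Then $\mathcal Z$ contains a continuous path whose first coordinate is semi-algebraic and whose second coordinate is not constant.

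\begin{proof}[Proof of Theorem~\ref{Finiteness}]
Suppose that there are infinitely many such points $x$. By Lemma~\ref{CyclesExceptional} and Theorem~\ref{Main}, both $h(x)$ and $|v\cdot v|$ are bounded polynomially in $d:=d(x)$. By Northcott's theorem $d$ is unbounded.

Twist $V$ so that it has weight $0$. Cover $C(\C)$ by finitely many relatively compact discs and sectors at the punctures, and fix a flat integral basis on each. By Schmid's nilpotent orbit theorem \cite{Sch}, the Hodge filtration is definable on each of these sets. By his norm estimates, on a sector with algebraic local parameter $u$ the coordinates of a vector are bounded by its Hodge norm times a polynomial in $\log|u|^{-1}$.

Each of the $d$ conjugates $x'$ of $x$ carries an integral Hodge class $v'$ with $v'\cdot v'=v\cdot v$, namely the class of the conjugate cycle. Its Hodge norm is $|v\cdot v|^{1/2}$. Liouville's inequality gives $\log|u(x')|^{-1}\ll d\,h(x)$. So the coordinates of $v'$ are bounded polynomially in $d$.

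One set $U$ of the cover contains a fixed positive proportion of the conjugates. Apply the counting theorem, with $\eta$ small and $d$ large, to
\[
\mathcal Z:=\{(v,z)\in(V_\R\setminus\{0\})\times U\mid v\in F^0_z\}.
\]
Let $E\subset\PP(V_\C)$ be the Zariski closure of the image of the first coordinate of the resulting path. Then $\dim E\leqslant1$, and $E$ meets $\PP(F^0_z)$ for uncountably many $z\in U$. Meeting $E$ is a Zariski closed condition on the Grassmannian. By analytic continuation and the density of the monodromy, $E$ meets $g\,\PP(F^0_z)$ for all $z\in U$ and all $g\in\mathrm{SO}(V_\C)$.

The group $\mathrm{SO}(V_\C)$ has two orbits on $\PP(V_\C)$, the quadric and its complement. The space $F^0_z$ has codimension at least $2$, and it is not isotropic because $h^{k,k}(V)\neq0$. So $\PP(F^0_z)$ meets each orbit in codimension at least $2$. By Kleiman's transversality theorem a general translate of $\PP(F^0_z)$ misses $E$. This is a contradiction.
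\end{proof}

\end{document}
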